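\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\newtheorem*{exa}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\ep}{\varepsilon}
\newcommand{\oc}{\mathsf{n}}
\newcommand{\Alt}{\mathsf{A}}
\newcommand{\hsl}{\hat{\mathfrak{sl}}}
\newcommand{\hgl}{\hat{\mathfrak{gl}}}
\newcommand{\no}[1]{\mathopen{:}#1\mathclose{:}}
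\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wh}{wh}

\title{Cohomology of quiver varieties, coset vertex algebras\\ and the AGT conjecture on $\C^2/\Z_l$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Belavin--Feigin and Nishioka--Tachikawa predicted a version of the AGT correspondence for $U(r)$ instantons on the orbifold $\C^2/\Z_l$.
On one side is the equivariant cohomology of the quiver varieties of type $\hat A_{l-1}$.
On the other side is a vertex algebra built from the coset $(\hsl(r)_k\oplus\hsl(r)_l)/\hsl(r)_{k+l}$.

We prove this conjecture for the pure gauge theory, for all $r\geq1$, $l\geq2$ and all framings.
We realize the cohomology as a space of singular vectors in the tensor product of a Verma module of $\hgl_r$ and a fermionic Fock space.
The isomorphism takes the intersection pairing to the contravariant form, and the fundamental classes to a Whittaker vector.
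Hence Nekrasov's partition function is the norm of this vector.
\end{abstract}

\tableofcontents

\section{Introduction}

The \textbf{quiver varieties} of type $\hat A_{l-1}$ are moduli spaces of $U(r)$ instantons on the orbifold $\C^2/\Z_l$.
Their equivariant cohomology carries an action of the affine Yangian (\cite{Nak01}, \cite{Var}).
The generating function of their equivariant volumes is Nekrasov's partition function of the pure gauge theory.
One would like to describe this representation without geometry, and to locate the fundamental classes in it.

For $l=1$ the answer is the \textbf{AGT correspondence} (\cite{AGT}, \cite{Gai}).
The cohomology is a Verma module of the W-algebra of $\mathfrak{gl}_r$, and the fundamental classes form its Whittaker vector.
This was proved by Schiffmann--Vasserot and Maulik--Okounkov (\cite{SV}, \cite{MO}).
Braverman--Finkelberg--Nakajima extended it to simply laced gauge groups (\cite{BFN}).

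\medskip

For $l\geq2$ it was conjectured in \cite{BF}, \cite{NT} and \cite{BBFLT} that the W-algebra has to be replaced by
\begin{equation}\label{conj}
\mathcal H\ \oplus\ \hsl(l)_r\ \oplus\ \frac{\hsl(r)_k\oplus\hsl(r)_l}{\hsl(r)_{k+l}},
\qquad \frac{k+r+l}{k+r}=-\frac{\ep_1}{\ep_2}.
\end{equation}
Here $\mathcal H$ is a Heisenberg algebra and $\ep_1,\ep_2$ are the equivariant parameters of $\C^2$.
For $r=l=2$ the last summand is essentially the Neveu--Schwarz algebra, and Belavin--Feigin conjectured that the partition function is the norm of its Whittaker vector.

For $r=1$ the last summand is absent and the representation is a Fock space.
Nagao identified the K-groups of these quiver varieties with the q-Fock space, sending the fixed points to vectors made from nonsymmetric Macdonald polynomials (\cite{Nag}).
The cohomological version is due to Kodera (\cite{Kod}), and the abelian AGT relations are treated in \cite{PSS}.
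For $r=l=2$ the partition function can be related to the one on $\C^2$ by formulas of blow-up type (\cite{BBFLT}, \cite{BS}).
For general $r$, the closest work we know is an announcement of Muthiah and Nakajima (\cite{MN}).
Following Ginzburg--Riche (\cite{GR}), it describes the intersection cohomology of these moduli spaces by singular vectors, with a sketch of proof in type $A$.
We are not aware of a proof of the conjecture for general $r$ and $l$.

\medskip

In this paper we give such a proof.
Let $M$ be a generic Verma module of $\hgl_r$, and let $\F$ be the Fock space of $rl$ charged fermions.
The singular vectors of a fixed finite weight in $M\otimes\F$ form a module over a \textbf{coset vertex algebra} which contains (\ref{conj}).
We identify this module with the cohomology of the quiver varieties.
The Hecke correspondences become currents, and differences of first Chern classes become explicit quadratic expressions in the coset.

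The tensor product of the \textbf{Whittaker vector} of $M$ and a Dirac sea in $\F$ is a Whittaker vector for the diagonal action.
We take its singular components as the Whittaker vector of the coset, and we prove that they are the fundamental classes (Theorem \ref{main}).
For $r=l=2$ they satisfy the equations of Belavin--Feigin (Example \ref{NS}).

\medskip

The proof has three steps.
First we write the quadratic operators on the leading terms of singular vectors, and recognize them as sums of \textbf{Dunkl operators}.
That Dunkl operators arise from affine Lie algebras in this way goes back to Arakawa--Suzuki--Tsuchiya (\cite{AST}).
See \cite{KN} for a finite analogue, and \cite{Ugl} for Yangian actions on Fock spaces of higher level.
Next we construct simultaneous eigenvectors and match them with the fixed points. This is the strategy of \cite{Nag}.
Finally we identify the Whittaker vector.
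The singular vectors have poles in the equivariant parameters, but the coset acts by operators without poles.
So pairing with the Whittaker vector defines a non-localized cohomology class, and its degree is zero.
A degree argument of this kind is used in \cite{BFN}.
The decomposition of Whittaker vectors under a coset was studied for $\hsl_2$ and $l=1$ in \cite{BFT}.

We do not treat gauge theories with matter, whose partition functions should be general conformal blocks of (\ref{conj}).

\medskip

In \S\ref{prelim} and \S\ref{geom} we fix notation and recall what we need from geometry.
In \S\ref{sing} we compute the action of the coset, and in \S\ref{eigen} we construct the eigenvectors.
The isomorphism is obtained in \S\ref{isom} and the Whittaker vector in \S\ref{whit}.

\section{Preliminaries}\label{prelim}

\subsection{Fock space}

\subsubsection{}
Fix integers $r\geq1$, $l\geq2$ and $l>c_1\geq\cdots\geq c_r\geq0$.
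Let $\A=\C[\ep_1,\ep_2,a_1,\ldots,a_r]$, with generators of degree $1$, and let $\A_+$ be the ideal they generate.
Vector spaces are over the fraction field $\R$ of $\A$.
We put $\hbar=\ep_1+\ep_2$.

Extend the indices to $j\in\Z$ by $a_{j+r}=a_j$ and $c_{j+r}=c_j-l$. The sequence $c_j$ is non-increasing.
Define $k,\Lambda_j\in\R$ by
\begin{equation}\label{param}
\hbar(k+r)=-l\ep_2,\qquad \hbar(j-\Lambda_j)=a_j+c_j\ep_2 .
\end{equation}
Then $\Lambda_{j+r}=\Lambda_j-k$.
The notation $p\equiv q$ means congruence modulo $l$ unless stated otherwise.
For a statement $P$, $\delta(P)$ is $1$ if $P$ holds and $0$ if not.

\subsubsection{}
A \textbf{site} is an element $(j,p)$ of $\Z^2/\Z(r,-l)$.
Its \textbf{flavor} is $j \bmod r$ and its \textbf{color} is $p\bmod l$.
A \textbf{state} is a set of sites which contains all sites with $lj+rp\ll0$ and none with $lj+rp\gg0$.
We say that its elements are occupied by particles.

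Let $\F$ be the semi-infinite wedge space which has the states as an orthonormal basis.
The operators $\psi^*_{jp}$ and $\psi_{jp}$ create and annihilate a particle at $(j,p)$.
They are the modes of $rl$ charged fermions, and $\F$ is the corresponding vertex superalgebra.
In its vacuum a site $(j,p)$ with $1\leq p\leq l$ is occupied if and only if $j\leq0$.

For $1\leq p\leq l$ we set $\oc_{jp}=\psi^*_{jp}\psi_{jp}$ and $\no{\oc_{jp}}=\oc_{jp}-\delta(j\leq0)$. The charge and the energy of color $p$ are
\[
\nu_p=\sum_{j\in\Z}\no{\oc_{jp}},\qquad
L_0^{(p)}=\sum_{j\in\Z}\left(\lceil j/r\rceil-\tfrac12\right)\no{\oc_{jp}} .
\]

\subsubsection{}
For $i\neq j$ and $p\neq q$ we set
\[
I^{(p)}_{ij}=\sum_{t\in\Z}\psi^*_{i+tr,p}\psi_{j+tr,p},\qquad
I_{ij}=\sum_{p=1}^lI^{(p)}_{ij}=\sum_{q\in\Z}\psi^*_{iq}\psi_{jq},\qquad
E_{pq}=\sum_{j\in\Z}\psi^*_{jp}\psi_{jq}.
\]
For $i=j\in\{1,\ldots,r\}$ we define $I^{(p)}_{ii}$ and $I_{ii}$ in the same way, using $\no{\oc_{jp}}$.

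For $1\leq i,j\leq r$, the operator $I^{(p)}_{i,j+nr}$ is the $n$-th mode of a $\hgl_r$ current $I^{(p)}_{ij}(z)$ of level $1$.
The $E_{pq}$ with $p\not\equiv q$ generate an action of $\hsl_l$ of level $r$, which commutes with all $I_{ij}$.
Its Chevalley generators are $e_p=E_{p,p+1}$ and $f_p=E_{p+1,p}$.
The current $E_p(z)=\sum_iI^{(p)}_{ii}(z)$ has zero mode $\nu_p$.
For $n>0$ its modes of index $n$ and $-n$ are $E_{p-nl,p}$ and $E_{p,p-nl}$.

\subsection{Coset vertex algebra}

\subsubsection{}
Let $\hgl_r$ be the affinization of $\mathfrak{gl}_r$ for the form $k\tr(xy)+\tr(x)\tr(y)$.
Its generators $J_{ij}$ are indexed in the same way as the $I_{ij}$.
Let $V$ be its universal affine vertex algebra.
It is the tensor product of $V_k(\mathfrak{sl}_r)$ and a Heisenberg algebra of nonzero level.

\begin{dfn}
The \textbf{coset} $\cC$ is the commutant of the diagonal currents $J_{ij}(z)+I_{ij}(z)$ in $V\otimes\F$.
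\end{dfn}

It contains the three summands of (\ref{conj}).
The first is the combination of $\sum_iJ_{ii}(z)$ and $\sum_pE_p(z)$ which is orthogonal to their sum.
The second is generated by the $E_{pq}$.
The third is the commutant of the diagonal $\hsl_r$ in $V_k(\mathfrak{sl}_r)\otimes L_l(\mathfrak{sl}_r)$.

\subsubsection{}\label{GKO}
Let $L^V(z)$ be the Sugawara field of $V$, and let $L^{(p)}(z)$ be the Virasoro field of the fermions of color $p$.
The following is the construction of Goddard--Kent--Olive (\cite{GKO}), up to a scalar.

\begin{lem}
For $1\leq p\leq l$, the coset $\cC$ contains the field
\[
W_p(z)=L^V(z)+kL^{(p)}(z)+\tfrac12\no{E_p(z)^2}-\sum_{i,j=1}^rJ_{ij}(z)I^{(p)}_{ji}(z).
\]
\end{lem}

\begin{proof}
The field $W_p$ commutes with the fermions of the other colors.
Let $x_n$ be the modes of $J+I^{(p)}$ attached to $x\in\mathfrak{gl}_r$.
Each of the four terms, regarded as a vector of $V\otimes\F$, is killed by $x_0$ and by $x_n$ for $n\geq2$.
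The operator $x_1$ sends them to
\[
J(x),\qquad kI^{(p)}(x),\qquad \tr(x)E_p,\qquad -\bigl(J(x)+kI^{(p)}(x)+\tr(x)E_p\bigr).
\]
The sum is zero.
\end{proof}

\subsubsection{}\label{S}
Let $\hat{\mathfrak n}$ be the span of the $J_{ij}$ with $i<j$.
Let $M$ be the Verma module generated by a vector $1_\Lambda$ with $\hat{\mathfrak n}1_\Lambda=0$ and $J_{ii}1_\Lambda=\Lambda_i1_\Lambda$ for $1\leq i\leq r$.
Since $k$ and the $\Lambda_i$ are algebraically independent, $M$ is irreducible (\cite{KK}).
It has a nondegenerate symmetric form for which $J_{ij}$ is adjoint to $J_{ji}$ and $1_\Lambda$ has norm $1$.
We give $M\otimes\F$ the product form.

\begin{dfn}
Let $\cS\subset M\otimes\F$ be the space of vectors which are killed by $J_{ij}+I_{ij}$ for $i<j$, and on which $J_{ii}+I_{ii}$ acts by $\Lambda_i+c_i$.
\end{dfn}

This space of \textbf{singular vectors} is a $\cC$-module.

\subsection{Notations for Young diagrams}

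\subsubsection{}\label{young}
Let $\Pi$ be the set of $r$-tuples $\lambda=(\lambda^1,\ldots,\lambda^r)$ of Young diagrams.
A \textbf{node} $X=(i,x,y)$ lies in column $x\geq0$ and row $y\geq0$ of the $i$-th diagram.
Its color is $c_i+x-y \bmod l$, and its \textbf{weight} is $[X]=a_i+x\ep_1+y\ep_2$.
Let $\bv(\lambda)=(v_p)_{p\in\Z/l\Z}$ count the nodes of $\lambda$ of each color, and let $\mathbf e_p$ be the coordinate vectors.
We put
\begin{gather*}
w_p=\sharp\{1\leq i\leq r\mid c_i\equiv p\},\qquad \mu_p=w_p+v_{p-1}-2v_p+v_{p+1},\\
d(\bv)=\sum_pw_pv_p-\tfrac12\sum_p(v_p-v_{p+1})^2 .
\end{gather*}
Then $d(\bv+\mathbf e_p)=d(\bv)+\mu_p-1$.

To $\lambda$ we attach the state $|\lambda\rangle$ in which the $y$-th row of $\lambda^i$, of length $x\geq0$, gives a particle at $(i,c_i+x-y)$.
These states form a basis of the subspace $\F_c$ on which $I_{ii}=c_i$.
Adding a node of color $p$ moves a particle from $(i,q)$ to $(i,q+1)$, where $q\equiv p$.
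The energy of $|\lambda\rangle$ exceeds that of $|\emptyset\rangle$ by $v_0$, and $\nu_p$ acts on it by
\[
\nu_p(\bv)=\sharp\{1\leq i\leq r\mid c_i\geq p\}+v_{p-1}-v_p\qquad(1\leq p\leq l).
\]
So the charges and the energy decompose $\F_c$ into the spaces $\F_\bv$ spanned by the $|\lambda\rangle$ with $\bv(\lambda)=\bv$.

\subsubsection{}\label{Z}
Let $A$ and $R$ run over the addable and the removable nodes of $\lambda$ of color $p$. We set
\[
Z_p^\lambda(u)=\frac{\prod_A(u-[A])}{\prod_R(u-[R]-\hbar)},\qquad
\zeta_{pq}(u)=\frac{\bigl(u(u-\hbar)\bigr)^{\delta(q\equiv p)}}{(u-\ep_1)^{\delta(q\equiv p+1)}(u-\ep_2)^{\delta(q\equiv p-1)}} .
\]
The character
\[
K^\lambda=\sum_{i=1}^re^{a_i}-(1-e^{\ep_1})(1-e^{\ep_2})\sum_{X\in\lambda}e^{[X]}
\]
has color $p$ part $K_p^\lambda=\sum_Ae^{[A]}-\sum_Re^{[R]+\hbar}$.
Hence $Z_p^\lambda$ has degree $\mu_p$, and for an addable node $X$ of color $p$ we have
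\begin{equation}\label{Zrec}
Z_q^{\lambda\cup X}(u)=Z_q^\lambda(u)\big/\zeta_{pq}(u-[X]).
\end{equation}
For such $X$ we define
\[
f(\lambda,X)=(-1)^{v_{p+1}}\Res_{u=[X]}\frac1{Z_p^\lambda(u)},\qquad
\pi(\lambda,X)=\frac1\hbar\Res_{u=[X]}\frac{Z_p^\lambda(u+\hbar)}{Z_p^\lambda(u)} .
\]
Both are nonzero, because the weights of two distinct addable or removable nodes never differ by an integer multiple of $\hbar$.

\begin{lem}
If $X\neq X'$ are addable nodes of $\lambda$, then
\begin{equation}\label{square}
\frac{f(\lambda,X)\,f(\lambda\cup X,X')}{f(\lambda,X')\,f(\lambda\cup X',X)}
=\frac{\pi(\lambda\cup X,X')}{\pi(\lambda,X')} .
\end{equation}
\end{lem}

\begin{proof}
Let $p,q$ be the colors of $X,X'$. Put $z=[X']-[X]$ and $\eta=(-1)^{\delta(q\equiv p+1)+\delta(q\equiv p-1)}$.
By (\ref{Zrec}), the left side is $\eta\,\zeta_{pq}(z)/\zeta_{qp}(-z)$ and the right side is $\zeta_{pq}(z)/\zeta_{pq}(z+\hbar)$.
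They agree since $\zeta_{pq}(z+\hbar)=\eta\,\zeta_{qp}(-z)$.
\end{proof}

\section{Cohomology of quiver varieties}\label{geom}

This section collects the geometric input.
We need the matrix elements of the Hecke correspondences in the fixed point basis.
We also need Nakajima's theorem that they generate the homology of the central fiber.

\subsection{Quiver varieties}

\subsubsection{}
Let $\Z_l\subset SL_2(\C)$ act on the moduli space of framed torsion free sheaves of rank $r$ on $\mathbb P^2$, with weights $c_1,\ldots,c_r$ on the framing.
The components of the fixed locus are the quiver varieties $\M(\bv)$ of type $\hat A_{l-1}$ with framing $(w_p)$.
Every framing of total dimension $r$ occurs in this way.
The variety $\M(\bv)$ is smooth of dimension $2d(\bv)$, and it has tautological bundles $\mathcal V_p$ of rank $v_p$.

The torus $T=(\C^*)^2\times(\C^*)^r$ acts on $\M(\bv)$, and $H^*_T(\mathrm{pt})=\A$.
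The fixed points are the $\lambda\in\Pi$ with $\bv(\lambda)=\bv$.
The weights of $\mathcal V_p$ at $\lambda$ are the weights of the nodes of color $p$.
The tangent space $T_\lambda$ is the part of color $0$ of
\begin{equation}\label{tangent}
\mathsf W^*\mathsf V+e^{-\hbar}\mathsf V^*\mathsf W-(1-e^{-\ep_1})(1-e^{-\ep_2})\mathsf V^*\mathsf V,
\end{equation}
where $\mathsf W=\sum_ie^{a_i}$ and $\mathsf V=\sum_{X\in\lambda}e^{[X]}$ (\cite{NY}).

\subsubsection{}
We set
\[
\bH=\bigoplus_\bv\bH_\bv,\qquad \bH_\bv=H^*_T(\M(\bv))\otimes_\A\R .
\]
The classes $b_\lambda$ of the fixed points form a basis.
The integral is defined by localization, so that $\int b_\lambda=1$.
The \textbf{intersection pairing} on $\bH_\bv$ is $(x,y)=(-1)^{d(\bv)}\int x\cup y$.
We write $1_\bv$ for the fundamental class.
Nekrasov's partition function is the generating function of the volumes $\int1_\bv$.

Let $D_p$ be the cup product with $c_1(\mathcal V_{p-1})-c_1(\mathcal V_p)$. Its eigenvalue on $b_\lambda$ is
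\[
D_p(\lambda)=\sum_{X\in\lambda\text{ of color }p-1}[X]\ -\sum_{X\in\lambda\text{ of color }p}[X].
\]

\subsection{Representation on the cohomology}

\subsubsection{}\label{hecke}
The Hecke correspondence in $\M(\bv)\times\M(\bv+\mathbf e_p)$ is smooth and carries a tautological line bundle $\mathcal L$.
At a fixed point $(\lambda,\lambda\cup X)$ the weight of $\mathcal L$ is $[X]$, and the tangent space is $T_\lambda+e^{[X]}(K_p^\lambda)^*-1$ (\cite{Nak98}, \S5; see also \cite{Neg}).

Let $f_{p,n}\colon\bH_\bv\to\bH_{\bv+\mathbf e_p}$ be the convolution with $(-1)^{v_{p+1}}c_1(\mathcal L)^n$, and let $e_{p,n}$ be its adjoint.
Up to signs, these are the generators of the affine Yangian in \cite{Var}.
We put $f_p=f_{p,0}$ and $e_p=e_{p,0}$.

\begin{prop}
We have
\[
f_{p,n}b_\lambda=\sum_X[X]^nf(\lambda,X)\,b_{\lambda\cup X},\qquad
e_{p,n}b_\lambda=\sum_X[X]^n\frac{\pi(\lambda\setminus X,X)}{f(\lambda\setminus X,X)}\,b_{\lambda\setminus X},
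\]
where $X$ runs over the addable, respectively removable, nodes of color $p$.
\end{prop}

\begin{proof}
The first formula is the localization theorem.
By (\ref{tangent}) and $l\geq2$,
\[
T_{\lambda\cup X}-T_\lambda=\bigl(e^{[X]}(K_p^\lambda)^*-1\bigr)+\bigl(e^{-[X]-\hbar}K_p^\lambda-e^{-\hbar}\bigr).
\]
The Euler class of the second bracket is $(-1)^{\mu_p-1}Z_p^\lambda([X]+\hbar)/\hbar$. Therefore
\[
(b_{\lambda\cup X},b_{\lambda\cup X})/(b_\lambda,b_\lambda)=\pi(\lambda,X)/f(\lambda,X)^2,
\]
which gives the second formula.
\end{proof}

It follows that
\begin{equation}\label{shift}
f_{p,n+1}=-[D_p,f_{p,n}],\qquad e_{p,n+1}=[D_p,e_{p,n}].
\end{equation}
A \textbf{monomial} is a vector $f_{p_m,n_m}\cdots f_{p_1,n_1}b_\emptyset$, and its \textbf{order} is $n_1+\cdots+n_m$.
Distinct nodes have distinct weights, so the monomials span $\bH$.
Since the pairing is nondegenerate, $\bH$ is irreducible under the $e_p$, $f_p$ and $D_p$.

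\subsubsection{}\label{generation}
Let $\fL(\bv)\subset\M(\bv)$ be the fiber over the origin of the map to the affine quiver variety.
It is projective and contains all fixed points.
The operators $f_{p,n}$ also act on the ordinary and on the equivariant homology of $\coprod_\bv\fL(\bv)$.

\begin{thm}[\cite{Nak01}, Theorem 7.3.5 and Propositions 12.3.2, 13.3.1; \cite{CB}]
If $\M(\bv)$ is nonempty, then $\fL(\bv)$ is connected and has no odd homology.
The space $H_*(\fL(\bv),\C)$ is spanned by the monomials.
\end{thm}

The last statement is formulated in \cite{Nak01} for K-groups. It passes to homology by the Chern character (see also \cite{Var}).

It follows that $\mathbf L_\bv=H^T_*(\fL(\bv))$ is a free $\A$-submodule of $\bH_\bv$ which contains the $b_\lambda$.
By the graded Nakayama lemma it is spanned over $\A$ by monomials.
A monomial of order $n$ in $\mathbf L_\bv$ has homological degree $2(d(\bv)-n)$.

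\section{Representation on the singular vectors}\label{sing}

We now define operators $\Sigma_p$ from the coset. They will correspond to the $D_p$.
A singular vector is determined by its leading term, which lies in the Fock space.
On leading terms $\Sigma_p$ is a quartic expression in the fermions, and we compute it.

\subsection{Leading terms}

\subsubsection{}
The \textbf{leading term} of $x\in M\otimes\F$ is the coefficient $\bar x\in\F$ of $1_\Lambda$.
Since $M$ is irreducible, it is isomorphic to the graded dual of $U(\hat{\mathfrak n})$ as an $\hat{\mathfrak n}$-module.
Each vector of $\F$ is killed by all but finitely many weight spaces of $U(\hat{\mathfrak n})$.
By Frobenius reciprocity, $x\mapsto\bar x$ is an isomorphism $\cS\to\F_c$.
It commutes with $e_p$ and $f_p$.

Let $\cS_\bv$ be the preimage of $\F_\bv$.
These spaces are the joint eigenspaces of the charges $\nu_p$ and the total energy, so they are mutually orthogonal.
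The vector $1_\Lambda\otimes|\emptyset\rangle$ is singular because $c_j$ is non-increasing. It spans $\cS_0$.

\subsubsection{}\label{Sigma}
Let $W_{p,0}$ be the zero mode of the field in Lemma \ref{GKO}.
Write $L_0^V=\Delta+\deg$ on $M$, where $\Delta$ is a scalar and $\deg1_\Lambda=0$.

\begin{dfn}
For $1\leq p\leq l$ we set
\[
\Sigma_p=\hbar\Bigl(W_{p,0}-\Delta+\sum_{q<p,\ q\not\equiv p}E_{pq}E_{qp}\Bigr).
\]
\end{dfn}

The sum is finite on each vector.
The operator $\Sigma_p$ is built from modes of $\cC$, and it preserves each $\cS_\bv$.
Written out, it is
\begin{equation}\label{Sigmaexp}
\Sigma_p=\hbar\Bigl(\deg+\,kL_0^{(p)}+\tfrac12\nu_p^2+\sum_{q<p}E_{pq}E_{qp}-\sum_{i=1}^r\sum_{j\in\Z}J_{ij}I^{(p)}_{ji}\Bigr).
\end{equation}
In particular it is self-adjoint.

\subsection{Formula on the Fock space}

\subsubsection{}\label{quartic}
We put
\[
Q^{ij}_{pq}=\psi^*_{jp}\psi_{jq}\psi^*_{iq}\psi_{ip},\qquad
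T_p=\sum_{i>j,\ q<p}Q^{ij}_{pq}-\sum_{i<j,\ q>p}Q^{ij}_{pq},
\]
where the sums are over $i,j,q\in\Z$.

\begin{prop}
On leading terms, $\Sigma_p$ acts by
\[
|\lambda\rangle\longmapsto\hbar\,T_p|\lambda\rangle+\bigl(D_p(\lambda)+s_p(\bv)\bigr)|\lambda\rangle,
\]
where $s_p(\bv)\in\A$ is a linear form which depends only on $p$ and $\bv=\bv(\lambda)$.
\end{prop}

\begin{proof}
Let $x\in\cS$. The leading term of $J_{ij}x$ is $0$ for $i>j$, is $\Lambda_i\bar x$ for $i=j$, and is $-I_{ij}\bar x$ for $i<j$.
By (\ref{Sigmaexp}), the operator $\hbar^{-1}\Sigma_p$ therefore acts on leading terms as
\[
-\sum_j\Lambda_j\no{\oc_{jp}}+\tfrac k2\nu_p+\tfrac12\nu_p^2
+\sum_{q<p}\sum_{i,j}Q^{ij}_{pq}
+\sum_{i<j}\sum_q\psi^*_{jp}\psi_{ip}\psi^*_{iq}\psi_{jq}.
\]
Only finitely many terms of the last two sums act nontrivially on a given state.

For $i\neq j$ and $q\neq p$ we have $\psi^*_{jp}\psi_{ip}\psi^*_{iq}\psi_{jq}=-Q^{ij}_{pq}$.
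So the terms with $i\neq j$ and $q\neq p$ in the last two sums add up to $T_p$.
The remaining terms are diagonal.
Those with $q=p$ give
\[
\sum_{i<j}\oc_{jp}(1-\oc_{ip})=\sum_jj\,\no{\oc_{jp}}-\tfrac12\nu_p(\nu_p+1).
\]
Those with $i=j$ give $\sum_j\oc_{jp}\,h(j,p)$, where $h(j,p)$ is the number of empty sites $(j,q)$ with $q<p$.
For an occupied site this is the length of the corresponding row.
By (\ref{param}), the diagonal part of $\Sigma_p$ is
\begin{equation}\label{diag}
\sum_j(a_j+c_j\ep_2)\no{\oc_{jp}}+\hbar\sum_j\oc_{jp}\,h(j,p)+\tfrac12\hbar(k-1)\nu_p .
\end{equation}

Suppose that the particle of a row of length $x$ and index $y$ is at $(j,p)$. Then $p=c_j+x-y$, so
\[
a_j+c_j\ep_2+\hbar x=(a_j+x\ep_1+y\ep_2)+p\ep_2 .
\]
Hence adding a node $X$ of color $p$ changes the first two sums in (\ref{diag}) by $-[X]-p\ep_2$.
Adding a node $X$ of color $p-1$ changes them by $[X]+\ep_1+p\ep_2$.
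Nodes of other colors have no effect.
Since $\hbar k$ is a linear form, the claim follows.
\end{proof}

From now on we write $\widetilde\Sigma_p$ for the operator which is $\Sigma_p-s_p(\bv)$ on $\cS_\bv$, and also for its action on $\F_c$.

\section{Simultaneous eigenvectors}\label{eigen}

The operators $\widetilde\Sigma_p$ alone do not have simple spectrum.
We therefore cut off the Dirac sea and place them in a larger commutative algebra.
This algebra is generated by symmetric polynomials in the Dunkl operators of the trigonometric Cherednik algebra.
We construct its eigenvectors and compute the action of $e_p$ and $f_p$ on them.

\subsection{Dunkl operators}

\subsubsection{}\label{dunkl}
Fix $d\geq2$ and an integer $q_0$ such that $N_i=c_i-q_0>d$ for $1\leq i\leq r$. Put $N=\sum_iN_i$.

Let $\cN$ be the vector space whose basis consists of the sequences of integers $\bj=(j_m)_{m\in\Z}$ with the following properties:
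\begin{itemize}
\item $j_{m+N}=j_m-r$;
\item exactly $N_i$ of $j_1,\ldots,j_N$ are congruent to $i$ modulo $r$.
\end{itemize}
For $m-n\notin N\Z$, let $\sigma_{mn}$ exchange $j_{m+tN}$ and $j_{n+tN}$ for all $t\in\Z$. We put $\sigma_m=\sigma_{m,m+1}$.
The \textbf{Dunkl operators} are
\[
Y_m\bj=(a_{j_m}-c_{j_m}\ep_1)\,\bj+\hbar\sum_{n>m,\ j_n\geq j_m}\sigma_{mn}\bj-\hbar\sum_{n<m,\ j_n<j_m}\sigma_{mn}\bj .
\]
The sums are finite, and $Y_{m+N}=Y_m-l\ep_1$.

\begin{lem}
The operators $Y_m$ commute with each other, and
\begin{equation}\label{daha}
Y_m\sigma_m-\sigma_mY_{m+1}=\hbar,\qquad
Y_n\sigma_m=\sigma_mY_n\quad(n-m\not\equiv0,1\bmod N).
\end{equation}
\end{lem}

\begin{proof}
The permutation $\sigma_m$ preserves the order of all pairs of indices except $(m,m+1)$ and its translates.
This gives the second relation.
In the first relation only this pair contributes, and its contribution is $\hbar\,\delta(j_m\geq j_{m+1})+\hbar\,\delta(j_m<j_{m+1})=\hbar$.

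By (\ref{daha}), conjugation by $\sigma_m$ permutes the commutators $[Y_n,Y_{n'}]$.
These commutators kill the non-increasing sequences, on which all $Y_n$ act by scalars.
The non-increasing sequences generate $\cN$ under the $\sigma_m$, so the commutators vanish.
\end{proof}

\subsubsection{}\label{blocks}
An inversion of $\bj$ is a pair $m<n$ with $j_m<j_n$, taken up to translation by $N$.
Exchanging an inversion decreases the number of inversions.
So $Y_m$ is triangular, with diagonal entries
\[
y_m(\bj)=a_{j_m}-c_{j_m}\ep_1+\hbar\,\sharp\{n>m\mid j_n=j_m\}.
\]
The class of $y_m(\bj)$ modulo $\hbar\Z$ determines $j_m$.
Hence there is a unique simultaneous eigenvector $\phi_\bj$ which is $\bj$ plus sequences with fewer inversions.
For $r=1$ it is a nonsymmetric Jack polynomial.

Let $\cB$ be a decomposition of $\Z$ into finite intervals, called \textbf{blocks}, which is invariant under translation by $N$.
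The $\sigma_m$ with $m$ and $m+1$ in the same block generate a finite group.
Let $\Alt_\cB$ be its antisymmetrizing idempotent, and put $\cN^\cB=\Alt_\cB\cN$.
A polynomial in the $Y_m$ is \textbf{block symmetric} if it is symmetric in the variables of each block.
By (\ref{daha}) such a polynomial commutes with $\Alt_\cB$.

\begin{lem}
The vectors $\Alt_\cB\phi_\bj$, where $\bj$ is strictly decreasing on each block, form a basis of $\cN^\cB$.
They are eigenvectors of the block symmetric polynomials, with pairwise distinct systems of eigenvalues.
\end{lem}

\begin{proof}
For these $\bj$, the vectors $\Alt_\cB\bj$ form a basis of $\cN^\cB$.
Each such $\bj$ has the fewest inversions in its orbit, so the transition to the $\Alt_\cB\phi_\bj$ is unitriangular.
The eigenvalues determine the multiset $\{y_m(\bj)\}$ on each block, and hence they determine $\bj$.
\end{proof}

\subsection{Eigenvectors in the wedge space}

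\subsubsection{}
A \textbf{configuration} is a set of $N$ sites, $N_i$ of which have flavor $i$.
Let $\wedge^N$ be the span of the corresponding finite wedges.
The operators $e_p$, $f_p$ and $T_p$ act on it by the same formulas as on $\F$.
For a particle $P$ of a configuration, at the site $(j,p)$, we put
\[
[P]=a_j+(p-c_j)\ep_1+\hbar\,\sharp\{q>p\mid(j,q)\text{ is occupied}\}.
\]
This does not depend on the representative $(j,p)$.

Let $\bp=(p_m)_{m\in\Z}$ be a non-decreasing sequence with $p_{m+N}=p_m+l$.
Its level sets $B_p=\{m\mid p_m=p\}$ define a decomposition $\cB$. The map
\[
\bj\longmapsto(j_1,p_1)\wedge\cdots\wedge(j_N,p_N)
\]
identifies $\cN^\cB$ with the span of the configurations which have $|B_p|$ particles of color $p$ for every $p$.
A shift of the index $m$ changes this identification only by a sign.

\begin{dfn}
For a configuration $\kappa$, let $\Psi_\kappa\in\wedge^N$ be the eigenvector of Lemma \ref{blocks} which corresponds to $\kappa$. It is defined up to a scalar.
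\end{dfn}

On $\Psi_\kappa$ the multiset $\{y_m\}_{m\in B_p}$ consists of the values $y_P=[P]-p\ep_1$, where $P$ runs over the particles of color $p$.

\subsubsection{}\label{edge}
Suppose that a particle $P$ of $\kappa$ is at $(j,p)$ and that $(j,p+1)$ is empty.
Let $\kappa^P$ be the configuration obtained by moving $P$ there.

\begin{prop}
The vector $f_p\Psi_\kappa$ is a linear combination of the $\Psi_{\kappa^P}$ with $P$ of color $p$.
Likewise, $e_p$ only reverses such moves.
The coefficient of $\Psi_{\kappa^P}$ in $f_p\Psi_\kappa$ and the coefficient of $\Psi_\kappa$ in $e_p\Psi_{\kappa^P}$ have product
\begin{equation}\label{edgeprod}
\prod_{P'}\frac{[P]-[P']+\hbar}{[P]-[P']}\ \prod_{P''}\frac{[P]-[P'']-\ep_2}{[P]-[P'']+\ep_1}.
\end{equation}
Here $P'\neq P$ runs over the particles of $\kappa$ of color $p$, and $P''$ runs over those of color $p+1$.
\end{prop}

\begin{proof}
Let $m$ be the last index in $B_p$.
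Let $\cB'$ be obtained from $\cB$ by moving $m$ and its translates to the next block.
Put $\alpha=|B_p|$ and $\beta=|B_{p+1}|+1$.
Under our identifications,
\[
f_p=\alpha\,\Alt_{\cB'}\colon\cN^\cB\to\cN^{\cB'},\qquad
e_p=\beta\,\Alt_\cB\colon\cN^{\cB'}\to\cN^\cB .
\]

Let $x\in\cN^\cB$ correspond to $\Psi_\kappa$. Write $x=\sum_Px_P$ with $Y_mx_P=y_Px_P$, where $P$ has color $p$.
Each $x_P$ is an eigenvector in $\cN^{\cB''}$, where $\cB''$ is the common refinement of $\cB$ and $\cB'$.
The eigenvalues of $\Alt_{\cB'}x_P$ are obtained from those of $x$ by moving $y_P$ from the block $p$ to the block $p+1$.
By Lemma \ref{blocks}, $\Alt_{\cB'}x_P$ is a multiple of $\Psi_{\kappa^P}$ if the next site is empty, and it is zero otherwise.
The same argument applies to $e_p$.

To find the coefficients, put $\rho_n=\hbar/(u-Y_n)$.
By (\ref{daha}) we have $\rho_{n+1}\sigma_n-\sigma_n\rho_n=-\rho_n\rho_{n+1}$.
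Write $\langle G\rangle=\Alt_\cB G\Alt_\cB$.
If $n,n+1\in B_p$ and $G$ commutes with $\sigma_n$, it follows that
\[
\langle\rho_n(1+\rho_{n+1})G\rangle=\langle\rho_{n+1}G\rangle .
\]
Hence $\langle\rho_n\prod_{n<n'\leq m}(1+\rho_{n'})\rangle=\langle\rho_m\rangle$ for every $n\in B_p$. Summing over $n$ gives
\[
\alpha\langle\rho_m\rangle=\Bigl\langle\,\prod_{n\in B_p}(1+\rho_n)-1\Bigr\rangle .
\]
We apply this to $x$ and take the residue at $u=y_P$. The result is
\[
\alpha\,\Alt_\cB x_P=\theta x,\qquad \theta=\prod_{P'}\Bigl(1+\frac\hbar{y_P-y_{P'}}\Bigr).
\]

Let $x'\in\cN^{\cB'}$ correspond to $\Psi_{\kappa^P}$, and let $x'_P$ be its component with $Y_m=y_P$.
The index $m$ is the first one in its block of $\cB'$. The same computation, with $1-\rho_n$ in place of $1+\rho_n$, gives
\[
\beta\,\Alt_{\cB'}x'_P=\theta'x',\qquad \theta'=\prod_{P''}\Bigl(1-\frac\hbar{y_P-y_{P''}}\Bigr).
\]
The differences in $\theta$ and $\theta'$ do not lie in $\hbar\Z$.
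So $\theta$ and $\theta'$ are nonzero, and hence so are $x_P$ and $x'_P$.
These two vectors have the same eigenvalues in $\cN^{\cB''}$, so $x_P=t\,x'_P$ for some $t\neq0$.
The two coefficients are $\alpha t\theta'/\beta$ and $\beta\theta/(\alpha t)$.
Their product is $\theta\theta'$, which is (\ref{edgeprod}).
\end{proof}

\subsubsection{}\label{cutoff}
Call a site \textbf{high} if it is $(i,q)$ with $1\leq i\leq r$ and $q>q_0$.
If $(j,p)$ is high, then so is $(j',p')$ for $j'\geq j$ and $p'\geq p$.

Let $|\lambda|\leq d$. In the state $|\lambda\rangle$ all sites which are not high are occupied, and so are the sites $(i,q_0+1)$.
We identify $\lambda$ with the configuration of its $N$ high particles.
This embeds $\F_\bv$ in $\wedge^N$ for $|\bv|=\sum_pv_p\leq d$.
For a particle $P$ of $\lambda$, the value $[P]$ is the weight of the first node outside the corresponding row.

\begin{prop}
Let $|\bv|\leq d$.
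\begin{enumerate}
\item[(1)] The $\Psi_\lambda$ with $\bv(\lambda)=\bv$ form a basis of $\F_\bv$.
\item[(2)] $\widetilde\Sigma_p\Psi_\lambda=D_p(\lambda)\Psi_\lambda$.
\item[(3)] If $|\bv|<d$, the actions of $f_p$ on $\F$ and on $\wedge^N$ agree on $\F_\bv$.
If $p\not\equiv q_0$, the actions of $e_p$ agree on $\F_\bv$.
\item[(4)] If $|\lambda|<d$ and $\kappa^P=\lambda\cup X$, the product (\ref{edgeprod}) for $\kappa=\lambda$ is $\pi(\lambda,X)\,g_p([X])$.
Here $g_p([X])\neq0$ depends only on $X$, and $g_p=1$ for $p\not\equiv q_0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Exchanging an inversion $m<n$ produces the sites $(j_n,p_m)$ and $(j_m,p_n)$. They are high if $(j_m,p_m)$ is high.
The exchange also preserves $\sum_{m=1}^N\lceil j_m/r\rceil$.
So $\Psi_\lambda$ is a combination of high configurations with the same size and the same number of particles of each color as $\lambda$.
These are the $\lambda'$ with $\bv(\lambda')=\bv$.

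(2) Consider $\sum_{m\in B_p}Y_m$.
Its terms $\sigma_{mn}$ with $n\in B_p$ and $j_n\neq j_m$ cancel in pairs.
Take a term with $j_m=i$, $j_n=j\neq i$ and $p_n=q\neq p$.
It replaces the factors $(i,p),(j,q)$ of a wedge by $(j,p),(i,q)$, so it acts as $-Q^{ij}_{pq}$.
Therefore
\[
\sum_{m\in B_p}Y_m\colon\ |\lambda\rangle\longmapsto\hbar\,T_p|\lambda\rangle+\Bigl(\,\sum_{P\text{ of color }p}y_P\Bigr)|\lambda\rangle .
\]
The sum of the $y_P$ differs from $D_p(\lambda)$ by a scalar which depends only on $\bv$.

On $\F$ the operator $T_p$ preserves $\F_\bv$.
All states in $\F_\bv$ contain every site which is not high, so only the terms involving four high sites contribute.
Hence $T_p$ acts on $\F_\bv$ in the same way in $\F$ and in $\wedge^N$.
By Proposition \ref{quartic}, $\widetilde\Sigma_p$ and $\sum_{m\in B_p}Y_m$ differ by that scalar on $\F_\bv$. This gives (2).

(3) No particle can move up into an occupied site $(i,q_0+1)$.
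A particle at such a site is moved down by $e_p$ only if $p\equiv q_0$.

(4) The product (\ref{edgeprod}) is $\hbar^{-1}\Res_{u=[X]}Z(u+\hbar)/Z(u)$, where
\[
Z(u)=\prod_{P'\text{ of color }p}(u-[P'])\ \Big/\prod_{P''\text{ of color }p+1}(u-[P'']-\ep_2).
\]
If $P'$ is at $(j,p)$ and $P''$ is at $(j,p+1)$, then $[P']=[P'']+\ep_2$ and their factors cancel.
The remaining $P'$ are the addable nodes of color $p$.
The remaining $P''$ give the factors $u-[R]-\hbar$ for the removable nodes $R$ of color $p$.
The only exception is that, when $p\equiv q_0$, the particles at $(i,q_0+1)$ also remain.
So $Z=Z_p^\lambda$ for $p\not\equiv q_0$, and otherwise
\[
g_p(u)=\prod_{i=1}^r\frac{u-a_i-N_i\ep_2}{u+\hbar-a_i-N_i\ep_2}.
\]
This is finite and nonzero at $[X]$, because $N_i>d$.
\end{proof}

\section{Isomorphism}\label{isom}

We normalize the eigenvectors so that $f_p$ has the same matrix elements as in geometry.
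No closed formula for the normalization is needed.
It is enough to check one identity for each pair of addable nodes.

\subsection{Normalizations}

\subsubsection{}\label{normal}
We keep the cutoff of \S\ref{eigen}.

\begin{lem}
The $\Psi_\lambda$ with $|\lambda|\leq d$ can be normalized so that $\Psi_\emptyset=|\emptyset\rangle$ and
\[
f_p\Psi_\lambda=\sum_Xf(\lambda,X)\Psi_{\lambda\cup X}\qquad(|\lambda|<d).
\]
\end{lem}

\begin{proof}
Choose any normalization with $\Psi_\emptyset=|\emptyset\rangle$.
Let $f'(\lambda,X)$ be the coefficient of $f_p$ from $\lambda$ to $\lambda\cup X$, and let $e'(\lambda,X)$ be the coefficient of $e_p$ in the opposite direction, both computed in $\wedge^N$.
By Proposition \ref{cutoff} (4), their product is $\pi(\lambda,X)g_p([X])\neq0$.

Let $X\neq X'$ be addable nodes of colors $p,q$.
On $\wedge^N$ the commutator $[e_q,f_p]$ is zero for $p\not\equiv q$.
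For $p\equiv q$ it is a scalar on the span of the configurations with given numbers of particles of each color.
So its coefficient from $\lambda\cup X'$ to $\lambda\cup X$ vanishes.
By Proposition \ref{edge} this means
\[
f'(\lambda\cup X',X)\,e'(\lambda\cup X,X')=e'(\lambda,X')\,f'(\lambda,X).
\]
Multiply by $f'(\lambda,X')f'(\lambda\cup X,X')$.
The factor $g_q([X'])$ cancels, and we find that $f'$ satisfies (\ref{square}).

Thus the product of the ratios $f'/f$ along a chain $\emptyset\subset\cdots\subset\lambda$ is unchanged when two consecutive independent nodes are exchanged.
Any two chains are connected by such exchanges.
We multiply $\Psi_\lambda$ by this product.
\end{proof}

\subsection{Action of the coset}

\subsubsection{}\label{iso}

\begin{thm}
There is a unique linear isomorphism $\Phi\colon\bH\to\cS$ such that
\[
\Phi(b_\emptyset)=1_\Lambda\otimes|\emptyset\rangle,\qquad
\Phi e_p=e_p\Phi,\qquad \Phi f_p=f_p\Phi,\qquad \Phi D_p=\widetilde\Sigma_p\Phi .
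\]
It maps $\bH_\bv$ to $\cS_\bv$, and it takes the intersection pairing to the contravariant form.
The $\cC$-module $\cS$ is irreducible.
\end{thm}

\begin{proof}
Identify $\cS$ with $\F_c$ by leading terms.
For each cutoff $(d,q_0)$, send $b_\lambda$ to the normalized $\Psi_\lambda$ for $|\lambda|\leq d$.
By Propositions \ref{hecke} and \ref{cutoff} and Lemma \ref{normal}, this map is bijective in degrees at most $d$.
It intertwines $f_p$ with $f_p$ and $D_p$ with $\widetilde\Sigma_p$ in this range.
By (\ref{shift}) these properties determine it on monomials.
So it does not depend on the cutoff, and we obtain $\Phi$.

Given $p$, choose $q_0\not\equiv p$, which is possible since $l\geq2$.
Then Proposition \ref{cutoff} (3) and (4) show that $\Phi$ intertwines $e_p$.

On $\cS$ the operator $\widetilde\Sigma_p$ is self-adjoint, and $e_p$ is adjoint to $f_p$.
So $e_{p,n}$ is adjoint to $f_{p,n}$ for both forms.
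Both forms give norm $1$ to the vacuum and make different degrees orthogonal.
Hence they agree on monomials.

A $\cC$-submodule of $\cS$ is graded by the Cartan currents of $\hsl_l$ and by the energy.
It is therefore stable under $e_p$, $f_p$ and $\widetilde\Sigma_p$.
These act irreducibly, by \ref{hecke}.
\end{proof}

\section{Whittaker vectors}\label{whit}

It remains to identify the fundamental classes.
We first show that pairing with the Whittaker vector is a polynomial functional of the same degree as the integral.
This forces the two to be proportional.
The constant is then computed at $\ep_1=\ep_2=a_i=0$, where it is a free fermion correlator.

\subsection{Whittaker functional}

\subsubsection{}\label{defwh}
Let $\wh\colon M\to\R$ be the functional defined by
\[
\wh(1_\Lambda)=1,\qquad \wh(\hbar J_{ji}\,m)=\delta(j=i+1)\wh(m)\quad(j>i,\ m\in M).
\]
It is the pairing with the Whittaker vector $\mathrm{Wh}$ in the completion of $M$.

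Let $|\nu(\bv)\rangle$ be the Dirac sea in which $(j,p)$, for $1\leq p\leq l$, is occupied if and only if $j\leq\nu_p(\bv)$.
It is killed by all $I_{ij}$ with $i<j$.
So $\mathrm{Wh}\otimes|\nu(\bv)\rangle$ is a Whittaker vector for the diagonal action.
Note that $|\nu(0)\rangle=|\emptyset\rangle$.

\begin{dfn}
The \textbf{Whittaker vector} of the coset consists of the orthogonal projections $\Omega_\bv$ of $\mathrm{Wh}\otimes|\nu(\bv)\rangle$ to $\cS_\bv$.
In other words,
\[
(\Omega_\bv,x)=\xi_\bv(x)\quad(x\in\cS_\bv),\qquad \xi_\bv=\wh\otimes\langle\nu(\bv)| .
\]
\end{dfn}

This makes sense because the form on $\cS_\bv$ is nondegenerate, by Theorem \ref{iso}.

\subsubsection{}\label{poly}

\begin{prop}
If $x\in\bH_\bv$ is a monomial of order $n$, then $\xi_\bv(\Phi x)$ lies in $\A$ and is homogeneous of degree $n-d(\bv)$.
\end{prop}

\begin{proof}
Let $M_\A\subset M$ be the $\A$-span of the products of the elements $\hbar J_{ji}$ with $j>i$, applied to $1_\Lambda$.
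We grade it by giving degree $1$ to each factor.
By (\ref{param}), $\hbar k$ and $\hbar\Lambda_i$ are linear forms in $\A$.
Hence every $\hbar J_{ij}$ acts on $M_\A$ with degree $1$.
Let $\F_\C$ be the $\C$-span of the states, placed in degree $0$.
By (\ref{Sigmaexp}), $\Sigma_p$ acts on $M_\A\otimes_\C\F_\C$ with degree $1$, and the scalars $s_p(\bv)$ also have degree $1$.
By (\ref{shift}), $\Phi x$ lies in $M_\A\otimes_\C\F_\C$ and has degree $n$.

We use a second grading, the height.
On $M$ the operator $J_{ji}$ has height $j-i$, and $1_\Lambda$ has height $0$.
On $\F$ the height is $\sum_{p=1}^l\sum_jj\,\no{\oc_{jp}}$.
The total height is preserved by $\Sigma_p$ and by $f_1,\ldots,f_{l-1}$, and it is raised by $r$ by $f_l$.
So the coefficient of $|\nu(\bv)\rangle$ in $\Phi x$ is an element of $M_\A$ of height
\[
rv_0+\sum_{p=1}^l\left[\binom{\nu_p(0)+1}2-\binom{\nu_p(\bv)+1}2\right].
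\]
This expression vanishes at $\bv=0$, and it increases by $\mu_p-1$ when $\bv$ is replaced by $\bv+\mathbf e_p$. Hence it equals $d(\bv)$.

The functional $\wh$ kills a product of elements $\hbar J_{ji}$ unless all factors have height $1$.
So it sends an element of degree $n$ and height $d(\bv)$ to a homogeneous polynomial of degree $n-d(\bv)$.
\end{proof}

\begin{cor}
If $\M(\bv)$ is nonempty, there is a constant $\gamma_\bv\in\C$ such that $\xi_\bv(\Phi x)=\gamma_\bv\int x$ for all $x\in\bH_\bv$.
\end{cor}

\begin{proof}
By \ref{generation} and the proposition, $\xi_\bv\circ\Phi$ maps $H^T_{2i}(\fL(\bv))$ to the part of $\A$ of degree $-i$.
So does the integral, because $\fL(\bv)$ is projective.
Both functionals therefore vanish on the classes with $i>0$.
Since $\fL(\bv)$ is connected, $\mathbf L_\bv$ is generated over $\A$ by these classes and a single $b_\lambda$.
We take $\gamma_\bv=\xi_\bv(\Phi b_\lambda)$, which has degree $0$.
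\end{proof}

\subsubsection{}\label{const}

\begin{prop}
We have $\gamma_\bv=\pm1$.
\end{prop}

\begin{proof}
The class $b_\lambda$ is an $\A$-linear combination of monomials, and $\int b_\lambda=1$.
So there is a monomial $x=f_{p_m,n_m}\cdots f_{p_1,n_1}b_\emptyset$ of order $d(\bv)$ with $\int x\neq0$.
Both $\int x$ and $\xi_\bv(\Phi x)$ are complex numbers, and we may compute them modulo $\A_+$.
We show that each of them is, up to sign, the coefficient of $(u_1\cdots u_m)^{-1}$ in
\begin{equation}\label{correl}
\prod_{t=1}^mu_t^{\,n_t-w_{p_t}}\prod_{s<t}(u_t-u_s)^{C_{p_sp_t}},
\end{equation}
expanded in $|u_m|\gg\cdots\gg|u_1|$. Here $C$ is the Cartan matrix of type $\hat A_{l-1}$.

By Proposition \ref{hecke}, $\int x$ is a sum over the ways of adding nodes $X_1,\ldots,X_m$.
Let $\lambda'$ consist of the first $m-1$ nodes.
The sum over $X_m$ is the sum of all residues of $u^{n_m}/Z^{\lambda'}_{p_m}(u)$, up to sign.
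This is the coefficient of $u^{-1}$ in the expansion at infinity.
By (\ref{Zrec}) it is a polynomial in $[X_1],\ldots,[X_{m-1}]$, so we can repeat the argument.
We find that $\pm\int x$ is the coefficient of $(u_1\cdots u_m)^{-1}$ in
\[
\prod_t\frac{u_t^{n_t}}{Z^\emptyset_{p_t}(u_t)}\prod_{s<t}\zeta_{p_sp_t}(u_t-u_s).
\]
Modulo $\A_+$ this is (\ref{correl}).

On $M_\A/\A_+M_\A$ the operators $\hbar J_{ij}$ with $i\leq j$ act by zero.
By (\ref{Sigmaexp}), the map $\wh\otimes1$ therefore intertwines $\widetilde\Sigma_p$ with $-\sum_j\psi^*_{jp}\psi_{j+1,p}$, modulo $\A_+$.
By (\ref{shift}) it intertwines $f_{p,n}$ with
\[
(-1)^n\sum_j\psi^*_{j,p+1}\psi_{j+n,p}=(-1)^n\Res_{u=0}\,u^n\psi^*_{p+1}(u)\psi_p(u),
\]
where $\psi_p(u)=\sum_j\psi_{jp}u^{-j}$ and $\psi^*_p(u)=\sum_j\psi^*_{jp}u^{j-1}$.
Note that $\psi^*_{l+1}(u)=u^{-r}\psi_1^*(u)$.
The boson--fermion correspondence (\cite{Kac}, \S14.10) gives
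\[
\langle\nu(\bv)|\,\psi^*_{p_m+1}(u_m)\psi_{p_m}(u_m)\cdots\psi^*_{p_1+1}(u_1)\psi_{p_1}(u_1)\,|\nu(0)\rangle
=\pm\prod_tu_t^{-w_{p_t}}\prod_{s<t}(u_t-u_s)^{C_{p_sp_t}} .
\]
So $\pm\xi_\bv(\Phi x)$ is the same coefficient of (\ref{correl}).
\end{proof}

\subsection{Main theorem}

\subsubsection{}\label{main}

\begin{thm}
Let $r\geq1$ and $l\geq2$, and let $k$ and $\Lambda$ be given by (\ref{param}).
\begin{enumerate}
\item[(1)] The map $\Phi$ identifies $\bigoplus_\bv H^*_T(\M(\bv))\otimes_\A\R$ with the irreducible module $\cS$ of the coset $\cC$.
The Hecke correspondences act as the Chevalley generators of $\hsl_l$, and $c_1(\mathcal V_{p-1})-c_1(\mathcal V_p)$ acts as $\Sigma_p-s_p(\bv)$.
\item[(2)] The intersection pairing is the contravariant form.
\item[(3)] For every $\bv$ we have $\Phi(1_\bv)=\pm\Omega_\bv$. In particular,
\[
\int_{\M(\bv)}1=(-1)^{d(\bv)}\,(\Omega_\bv,\Omega_\bv).
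\]
\end{enumerate}
\end{thm}

\begin{proof}
Parts (1) and (2) are Theorem \ref{iso}.
By Corollary \ref{poly} and Proposition \ref{const}, we have $(\Omega_\bv,\Phi x)=\pm\int x=\pm(1_\bv,x)$ for all $x\in\bH_\bv$.
With (2) this gives (3).
\end{proof}

\subsubsection{}\label{slr}
For $r\geq2$ the partition function involves only the last summand of (\ref{conj}).
Let $M'\subset M$ be the Verma module of $\hsl_r$ generated by $1_\Lambda$.
Let $L\subset\F$ be the $\hsl_r$-module generated by $|\nu(\bv)\rangle$.
It is irreducible and integrable of level $l$.
Its highest weight is $\sum_{p=1}^l\omega_{\nu_p(\bv)}$, where $\omega_i$ $(i\in\Z/r\Z)$ are the fundamental weights.

\begin{cor}
If $r\geq2$, then $\Omega_\bv$ lies in $M'\otimes L$.
Thus $(-1)^{d(\bv)}\int1_\bv$ is the norm of a singular component of $\mathrm{Wh}\otimes|\nu(\bv)\rangle$ in $M'\otimes L$.
This component is a vector in a module over $(\hsl(r)_k\oplus\hsl(r)_l)/\hsl(r)_{k+l}$.
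\end{cor}

\begin{proof}
The orthogonal projection of $M\otimes\F$ onto $M'\otimes L$ commutes with the diagonal $\hsl_r$, with the charges and with the energy.
Its image is killed by the positive modes of the central currents. So it preserves $\cS_\bv$.
For $r\geq2$ the functional $\wh$ vanishes on the image of the negative modes of the central current.
So the projection fixes $\mathrm{Wh}\otimes|\nu(\bv)\rangle$, and hence it fixes $\Omega_\bv$.
\end{proof}

\subsubsection{}\label{NS}

\begin{exa}
Let $r=l=2$ and $c_1=c_2=0$.
For $v_0=v_1$ and for $v_0=v_1+1$, the module $L$ has highest weight $2\omega_0$ and $2\omega_1$ respectively.
The sum of these two modules is the Fock space of three Neveu--Schwarz fermions $\chi^+,\chi^0,\chi^-$.
Its highest weight vectors are $|0\rangle$ and $\chi^+_{-1/2}|0\rangle$.

The Neveu--Schwarz algebra acts on the singular vectors (\cite{GKO}).
Its supercurrent $G(z)$ is a linear combination of the invariant pairing of $J(z)$ with $\chi(z)$ and of $\chi^+(z)\chi^0(z)\chi^-(z)$.
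The only elements $J_{ij}$ with $i<j$ which act nontrivially on $\mathrm{Wh}$ are $J^+_0$ and $J^-_1$.
So $G_{1/2}$ exchanges $\mathrm{Wh}\otimes|0\rangle$ and $\mathrm{Wh}\otimes\chi^+_{-1/2}|0\rangle$ up to nonzero constants, and $G_s$ kills both for $s\geq3/2$.
The $G_s$ commute with the projection to the singular vectors. Therefore
\[
G_{1/2}\,\Omega_{(n+1,n)}\propto\Omega_{(n,n)},\qquad
G_{1/2}\,\Omega_{(n+1,n+1)}\propto\Omega_{(n+1,n)},\qquad
G_s\,\Omega_\bv=0\quad(s\geq3/2),
\]
with constants independent of $n$.
These are the Whittaker equations of \cite{BF}.

For $\bv=(1,0)$ the quiver variety is $T^*\mathbb P^1$.
Put $\ell=\Lambda_1-\Lambda_2$. The singular vector with leading term of norm $1$ has norm $(\ell+2)/\ell$, and $\xi_\bv$ takes the value $\pm\sqrt2/(\hbar\ell)$ on it. Hence
\[
(\Omega_\bv,\Omega_\bv)=\frac2{\hbar^2\ell(\ell+2)}=\frac2{(a_1-a_2)^2-\hbar^2}=-\int_{T^*\mathbb P^1}1 .
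\]
\end{exa}

\end{document}
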